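\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\def\eps{\varepsilon}
\def\E{\mathbb E}
\def\R{\mathbb R}
\def\T{\mathbb T}
\def\cB{\mathcal B}
\def\cD{\mathcal D}
\def\cL{\mathcal L}
\def\cM{\mathcal M}
\def\la{\langle}
\def\ra{\rangle}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\av}[1]{\la\!\la #1\ra\!\ra}

\begin{document}

\title[The Stokes--Einstein relation for a hard body]{A hard body in a dilute gas:\\ from elastic collisions\\ to the Stokes--Einstein relation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive Einstein's theory of Brownian motion for an impenetrable macroscopic body in a deterministic gas of hard spheres at equilibrium. The diffusion coefficient of a smooth ball lies between $k_BT/6\pi\eta R$ and $k_BT/4\pi\eta R$. The displacement of a rough ball converges to the Gaussian process predicted by hydrodynamics, with diffusion coefficient $k_BT/6\pi\eta R$ and a $t^{-3/2}$ velocity tail.
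\end{abstract}

\maketitle

Einstein and Sutherland predicted in 1905 that a ball of radius $R$, suspended in a fluid of viscosity $\eta$, diffuses with coefficient $k_BT/6\pi\eta R$. We obtain this law from Newton's equations for a dilute gas. All collisions are elastic, and only the initial condition is random.

\section{Three descriptions of a suspended body}

\subsection{The mechanical description}
The body is a finite union $\cB$ of disjoint closed balls in $\T:=(\R/L\mathbb Z)^3$. It moves by translation, with position $X$ and velocity $V$, and we set $\Omega:=\T\setminus\cB$. The molecules are spheres of unit mass and diameter $\eps$, with coordinates $z_i=(x_i,v_i)$, subject to
$$|x_i-x_j|\ge\eps\,,\qquad x_i-X\in\overline\Omega\,.$$
The motion is free until one of these constraints is saturated. The two objects concerned then exchange the normal impulse which conserves momentum and energy. This defines a flow almost everywhere, as in \cite{Al}.

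The activity $\mu$ and the mean free path $\alpha$ are related by
$$\mu\eps^2=\alpha^{-1}.$$
The body has mass $m\mu$ with $m>0$ fixed, which is comparable to the mass of the displaced gas. The system is in its invariant state at temperature $1$. Thus $X$ is uniform, $V$ is an independent centred Gaussian vector with covariance $(m\mu)^{-1}{\rm Id}$, and $N$ molecules are found in an allowed configuration with density proportional to
$$\frac{\mu^N}{N!}\prod_{i\le N}M(v_i)\,,\qquad M(v):=(2\pi)^{-3/2}e^{-|v|^2/2}.$$

Two bodies are of particular interest. The \emph{smooth ball} is $\{|x|\le R\}$. The \emph{rough ball} $\cB_\ell$ is obtained by coating it with the beads of radius $1/(4\ell)$ centred at the points $c\in\ell^{-1}\mathbb Z^3$ such that $1<\ell(|c|-R)<10$.

\subsection{The kinetic description}
The fluctuations of the gas, seen from the body, are described by
$$\zeta_t(h):=\mu^{-1/2}\Big(\sum_ih\big(x_i(t)-X(t),v_i(t)\big)-\E\sum_ih(x_i-X,v_i)\Big).$$
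By the cluster expansion \cite{Ru}, $\zeta_t$ is asymptotically a white noise on $L^2(Mdxdv)$, and $\|\zeta_t(h)\|_{L^p}\le C\|h\|_{L^p(Mdxdv)}$ for $p=2,4$. The linearized collision operator is
$$\cL h:=\int\big(h(v)+h(v_*)-h(v')-h(v_*')\big)\big((v-v_*)\cdot\omega\big)_+M(v_*)\,dv_*d\omega\,,$$
where $v',v'_*$ are the scattered velocities. Its multiplicative part is the collision frequency $b(v)$, which satisfies $0<b_0\le b(v)\le C\la v\ra$. The deviation from the linearized Boltzmann equation during an interval $I=[t',t'']$ is
$$\cM_I(h):=\zeta_{t''}(h)-\zeta_{t'}(h)-\int_I\zeta_t\big(v\cdot\nabla_xh-\alpha^{-1}\cL h\big)\,dt\,.$$
Let $A:=v\otimes v-\frac13|v|^2{\rm Id}$ and $\tilde A:=\cL^{-1}A$. The shear viscosity of the gas is
$$\eta:=\mu\alpha\nu\,,\qquad\nu:=\frac1{10}\int A:\tilde A\,M\,dv\,.$$

\subsection{The hydrodynamic description}
On the viscous time scale $t=\tau/\alpha$, we set
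$$W(\tau):=\sqrt\mu\,V(\tau/\alpha)\,,\qquad Y(\tau):=\int_0^\tau W(\tau')\,d\tau',$$
and, for a unit vector $e$ and $\lambda>0$,
$$\cD(\lambda):=\int_0^\infty e^{-\lambda\tau}\,\E\big[(W(\tau)\cdot e)(W(0)\cdot e)\big]\,d\tau\,.$$
In the original units, the diffusion coefficient at frequency $\lambda\alpha$ is $\cD(\lambda)/(\mu\alpha)$. Einstein's prediction is therefore $\cD(0^+)=1/(6\pi\nu R)$.

More precisely, the unsteady Stokes drag on a ball with no slip \cite{LL} leads to the prediction \cite{HM}
\begin{equation}\label{Dstar}
\cD_*(\lambda):=\Big(\big(m+\tfrac{2\pi}3R^3\big)\lambda+6\pi R^2\sqrt{\nu\lambda}+6\pi\nu R\Big)^{-1}.
\end{equation}
This is the Laplace transform of a correlation function $C_*(\tau)\sim\frac1{12}(\pi\nu\tau)^{-3/2}$ as $\tau\to\infty$. Let $Y_*$ be the centred Gaussian process in $\R^3$ with covariance $\int_0^\tau\!\int_0^{\tau'}C_*(|\sigma-\sigma'|)\,d\sigma d\sigma'\,{\rm Id}$. As $\Theta\to\infty$, the process $\Theta^{-1/2}Y_*(\Theta\,\cdot)$ converges to a Brownian motion with diffusion coefficient $1/(6\pi\nu R)$.

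\subsection{The Stokes--Einstein relation}
We call \emph{hydrodynamic limit} the limit $\eps\to0$ followed by $\alpha\to0$. A quantity is said to vanish in this limit if the iterated $\limsup$ of its modulus is zero.

\begin{Thm}\label{smooth}
Consider the smooth ball, and let $\lambda>0$. In the hydrodynamic limit followed by $L\to\infty$, all the limit points of $\cD(\lambda)$ lie in $[\cD_*(\lambda),1/(4\pi\nu R)]$. Letting then $\lambda\to0$, the diffusion coefficient lies asymptotically between $1/(6\pi\eta R)$ and $1/(4\pi\eta R)$.
\end{Thm}

\begin{Thm}\label{rough}
Consider the rough ball $\cB_\ell$. In the hydrodynamic limit followed by $L,\ell\to\infty$, the displacement $Y$ converges in law to $Y_*$ in $C([0,T];\R^3)$ for every $T$, and its covariance converges as well.
\end{Thm}

The no-slip condition in Theorem \ref{rough} is a consequence of the geometry, since all reflections are specular. Let us point out what is not proved. For the smooth ball one expects the perfect slip value $1/(4\pi\eta R)$, and we only obtain the two bounds. The orientation of the rough ball is frozen; this is no restriction for the smooth ball, which feels no torque. Finally the limits are iterated, without rates, so that the displacements we describe remain small compared with $R$.

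\section{Massive bodies in a gas: earlier results, and outline of the proof}

\subsection{Massive particles}
Holley \cite{Ho} and D\"urr, Goldstein and Lebowitz \cite{DGL} derived the Langevin equation for a heavy particle in an ideal gas. Bodineau, Gallagher and Saint-Raymond \cite{BGSR} did so in a gas of hard disks, for a body whose size is a slowly diverging multiple of $\eps$. In these works the body is much smaller than the mean free path. It does not set the gas in motion, and the viscosity plays no role.

In the opposite regime, the physical theory starts from fluctuating hydrodynamics \cite{HM}, from the Boltzmann equation \cite{vBD}, or from Green--Kubo formulas \cite{IS}. We know of no earlier proof for an impenetrable body in a deterministic gas.

\subsection{The gas alone}
Lanford's theorem \cite{La} was extended to the lifespan of regular solutions by Deng, Hani and Ma, who deduced fluid equations from it \cite{DHM}. The corresponding central limit theorem is in \cite{OA}. At equilibrium, the fluctuations are known for all kinetic times \cite{BGSS1,BGSS2,LB}. We use the following consequence of the convergence of moments proved in \cite{BGSS1,BGSS2}, which is stated for a general mean free path in \cite[Section 2]{BGSS3}. Here $W_2$ is the quadratic Wasserstein distance.

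\begin{Thm}[\cite{BGSS1,BGSS2}]\label{free}
Fix $\alpha$ and remove the body. As $\eps\to0$, any finite family of variables $\cM_I(h)$, with $h$ smooth and compactly supported, converges in $W_2$ to the centred Gaussian family with covariance
\begin{equation}\label{cov}
\frac2\alpha\,|I\cap I'|\int h\,\cL h'\,M\,dxdv\,.
\end{equation}
\end{Thm}

\subsection{The gas away from the body}
Let $\mathcal S$ be the space of finite sums of products $\psi(x)p(v)$, with $\psi\in C_c^\infty(\Omega)$ and $\la v\ra^qp\in L^2(Mdv)$ for all $q$. An \emph{observable} is a linear, or a bounded Lipschitz, function of finitely many variables $\sqrt\mu\,V(t)$, $\zeta_t(f)$, $\int_I\zeta_t(f)dt$, with $f\in L^2(Mdxdv)$. We set
$$K:=K_0\log(1/\alpha)\,,$$
where $K_0$ is a large absolute constant. Our main estimate is the following.

\begin{Thm}\label{interior}
Let $\beta\ge1$ and $h_1,\dots,h_p\in\mathcal S$. There is a constant $C$ such that, for small $\alpha$ and all intervals $I_1,\dots,I_p\subset[s+K\alpha,s+(\beta+1)K\alpha]$, the following bounds hold up to errors vanishing as $\eps\to0$.

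{\rm(i)} The vector $(\cM_{I_j}(h_j))_{j\le p}$ is at $W_2$ distance at most $C\alpha^6$ from the Gaussian vector with covariance \eqref{cov}.

{\rm(ii)} If the observable $F$ only involves times $t\le s$, then
$$|\Cov(F,\cM_{I_j}(h_j))|\le C\alpha^6\|F\|_{L^2}\,.$$
\end{Thm}

\subsection{Outline of the proof}
The results on the gas alone rest on the fact that a molecule influences few others in a finite time. The body should destroy this property. Removing one molecule changes $V$ by $O(\eps^2)$, which perturbs all the molecules reflected afterwards, and each collision amplifies the perturbation by $\eps^{-1}$. We make no attempt to describe the resulting correlations. We show instead that they cannot act far from the body.

In Section \ref{sec-kick} we prove that a polynomially small random kick does not change the law of the observables. In Section \ref{sec-sums} we bound sums over collisions using only the invariant measure, in the spirit of \cite{BGSS1}. In Section \ref{sec-trees} we write $\cM_I(h)$ as an orthogonal sum over collision trees, evaluated at time $s$. Its square norm is carried by trees which do not reach the body and which contain a long chain of collisions. The kick erases such terms, and Theorem \ref{interior} follows. In Section \ref{sec-hydro}, this interior information and the conservation laws confine $\cD(\lambda)$ between the mobilities for stick and slip boundary conditions.

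\section{Insensitivity to a small kick}\label{sec-kick}

Let $Z$ be the state at time $s$, and let $\xi=(\xi_i)$ be independent vectors, uniform in $[0,1]^3$. We write $Z+\sigma\xi$ for the state in which each $v_i$ is replaced by $v_i+\sigma\xi_i$. The \emph{kicked path} follows the orbit of $Z$ before time $s$ and the orbit of $Z+\sigma\xi$ afterwards. Since $N\le C\eps^{-3}$, the law of $Z+\sigma\xi$ has density at most $1+o(1)$ with respect to that of $Z$ when $\sigma\le\eps^5$, outside an event of superpolynomially small probability.

\begin{Prop}\label{kick}
There is an absolute integer $k\ge6$ such that the following holds with $\sigma:=\eps^{k-1}$, for fixed $\alpha$ and $T$. The kicked path can be coupled with an equilibrium orbit in such a way that the differences between their values of $X(s)$, and of any observable on $[s-T,s+T]$, tend to zero in probability.
\end{Prop}

The proof is a quantitative form of the classical shadowing argument. It relies on the monotonicity of dispersing billiards \cite{SC}.

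\begin{proof}
In the variables $q=(x_1,\dots,x_N,\sqrt{m\mu}\,X)$, lifted to the universal cover, the system is a billiard outside convex cylinders. In this proof, the exponents $C$ are absolute.

\smallskip\noindent{\bf Step 1. Regular paths.}
Cover $[s-T,s+T]$ by a grid $t_0<\dots<t_J$ of mesh $\theta$ containing $s$. We call a path regular if $|\dot q|\le\eps^{-2}$ and if each step is of one of two kinds:
\begin{itemize}
\item the path stays at distance at least $\theta^2$ from all cylinders;
\item it has exactly one collision, with normal speed at least $\theta^2$; its endpoints are at distance at least $\theta^2$ from that cylinder, and it stays at distance at least $\theta^2$ from the other ones.
\end{itemize}
At a given time, two distinct cylinders are within distance $2\theta\eps^{-2}$ of $q$ with probability at most $\eps^{-C}\theta^2$, because two independent relative positions must lie in thin shells. A single cylinder violates the other requirements in a given step with probability at most $\eps^{-C}\theta^2$ as well. We take for $\theta$ a large power of $\eps$. By invariance and a union bound, the kicked path is then regular with probability $1-o(1)$.

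\smallskip\noindent{\bf Step 2. Shadowing.}
Near the $j$-th step of a regular path, let $S_j(q,q')$ be the action of the billiard segment joining $q$ to $q'$ in time $\theta$. Along a Jacobi field, $\delta q\cdot\delta\dot q$ has derivative $|\delta\dot q|^2$ and nonnegative jumps, while $|\delta q|$ is continuous \cite{SC}. Hence $|\delta q'|\ge\theta|\delta\dot q|$ when $\delta q=0$. It follows that $S_j$ is defined on a ball of radius $\eps^C$, where its derivatives of order at most three and $(\partial_q\partial_{q'}S_j)^{-1}$ are bounded by $\eps^{-C}$.

The Hessian of $S_j$ is the increment of $\delta q\cdot\delta\dot q$, which is at least $(|\delta q'|-|\delta q|)^2/\theta$. Therefore the total action $S:=\sum_jS_j(q_j,q_{j+1})$, with $q_0$ and $q_J$ fixed, satisfies $\nabla^2S\ge\eps^C$.

The kicked path solves $\nabla S=f$, where $f$ depends only on $\xi$ and $|f|\le\sigma\eps^{-2}$. If $k$ is large, the inverse function theorem gives a solution of $\nabla S=0$ with the same endpoints, at distance at most $\sigma\eps^{-C}$. This is a true orbit. We call $\Psi_\xi(Z)$ its state at time $s$.

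\smallskip\noindent{\bf Step 3. Law of the shadow.}
For fixed $\xi$, the map $\Psi_\xi$ is injective on regular data, since the solution of $\nabla S=f$ near a given orbit is unique by convexity. With or without the kick, linearizing this equation gives
$$\Big|\det\frac{\partial(q_0,q_J)}{\partial Z}\Big|=\frac{\det\nabla^2S}{\prod_j|\det\partial_q\partial_{q'}S_j|}\,\cdot$$
The logarithm of the right-hand side is $\eps^{-C}$-Lipschitz. Thus the Jacobian of $\Psi_\xi$ is $1+O(\sigma\eps^{-C})$, and so is the ratio of the Gibbs densities at $Z$ and $\Psi_\xi(Z)$. For large $k$, the law of $\Psi_\xi(Z)$ is therefore at total variation distance $o(1)$ from equilibrium.

The positions of the two paths differ by $O(\sigma\eps^{-C})$. So do their velocities, except in the steps containing a collision. A given time lies in such a step with probability at most $\eps^{-C}\theta$. This proves the result for bounded Lipschitz test functions, and the general case follows by density.
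\end{proof}

\section{Sums over collisions}\label{sec-sums}

In this section and the next, positions are measured in a fixed frame. We fix a time $s$ and small numbers $0<\vartheta<r/4$, and we condition on $|X(s)|\le\vartheta$. All times lie in $[s-1,s+1]$. In this section the constants may depend on $\alpha$.

An event is \emph{negligible} if its probability is $O(\eps^q)$ for all $q$. For a family $H=(H_\eps)$ of random variables, define the seminorm
$$\tn H:=\inf\ \limsup_{\eps\to0}\|(H_\eps-c_\eps)\mathbf 1_{\mathcal G_\eps}\|_{L^2}\,,$$
where the infimum is over constants $c_\eps$ and events $\mathcal G_\eps$ with negligible complement. If $\|H\|_{L^4}$ is polynomially bounded, $\tn H$ is the $\limsup$ of the standard deviation.

Outside a negligible event, $\sup_t|X(t)-X(s)|\le\sqrt\eps$. By invariance, the law at each time is then bounded by $1+o(1)$ times the equilibrium measure conditioned on $|X|\le\vartheta+\sqrt\eps$. Hence $\tn\cdot$ can be estimated, for functions of the state at one time and for their time integrals, by static computations at fixed $|X|\le r/2$.

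\subsection{Static sums}
A \emph{ghost} is a freely moving particle whose initial condition is integrated against $\mu M\,dxdv$. Let $g$ be a function of $n$ particles, all at distance at least $r$ from $\cB$. For $P\subset\{1,\dots,n\}$, let $S_t^P(g)$ be $\mu^{-1/2}$ times the sum of $g$ at time $t$, where the arguments in $P$ run over distinct molecules and the others are ghosts. We set
$$I_t(g):=\sum_P(-1)^{n-|P|}S^P_t(g)\,.$$
With $\varpi:=\prod_iM^{1/2}(v_i)$, define
$$\|g\|_1:=\mu^{n-1}\int|g|\varpi\,dZ\,,\qquad[g]:=\max_{Q\ne\emptyset}\ \sup_{z_Q}\ \mu^{n-|Q|}\int|g|\varpi\,dz_{Q^c}\,.$$

\begin{Lem}\label{static}
The following estimates hold uniformly in $|X|\le r/2$.

{\rm(i)} For $n\le2|\log\eps|$, there is a constant $c$ independent of $X$ such that
$$\E\big[(S^P_t(g)-c)^2\,|\,X\big]\le e^{Cn^2}[g]\,\|g\|_1\,.$$

{\rm(ii)} If $g,g'$ have fixed numbers $n,n'$ of arguments and $[g],[g']$ are bounded, then
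$$\Cov\big(I_t(g),I_t(g')\,|\,X\big)=\mathbf 1_{n=n'}\,\mu^{n-1}\sum_{\pi\in\mathfrak S_n}\int g\,(g'\circ\pi)\,M^{\otimes n}+O(\eps)\,.$$
\end{Lem}

\begin{proof}
The rescaled correlation function $\rho(x_1,\dots,x_n)$ vanishes if two of the points overlap. Otherwise it is the probability that no molecule lies within distance $\eps$ of them, so that $1-Cn\eps\le\rho\le1$. Since $\mu\eps^3\to0$, disagreement percolation \cite{HT} gives
$$|\rho(x_A,x_B)-\rho(x_A)\rho(x_B)|\le C\sum_{a\in A,\,b\in B}e^{-|x_a-x_b|/\eps}.$$
It also shows that, at distance $r$ from $\cB$, the correlation functions and the law of the gas are exponentially close to those without the body. This takes care of the dependence of the mean on $X$.

Expand the variance over pairs of tuples. Disjoint tuples contribute at most $Cn^2\mu\eps^3[g]\|g\|_1$. There are at most $(2n)^n$ patterns of intersecting tuples. Each contributes at most $[g]\|g\|_1$, as one sees by integrating first the variables which belong only to the second tuple. This proves (i).

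In the intersecting terms, replacing $\rho$ by $1$ costs $O(\eps)$, since an overlap of two points brings a factor $\mu\eps^3$. The covariance in (ii) is therefore that of a Poisson process up to $O(\eps)$. The latter is given by the Wiener--It\^o isometry \cite[Chapter 12]{LP}.
\end{proof}

\subsection{Connected configurations}
Two particles make a \emph{contact} when they reach distance $\eps$ while approaching each other. A \emph{rule} for $n$ particles consists of $n-1$ stages. During a stage, the particles of a prescribed subset move as hard spheres and the others move freely. The stage ends at the contact of prescribed rank of a prescribed pair. A prescribed member of this pair is then deleted, and the rule says whether the other one is scattered. We say that $(t,Z)$ \emph{obeys} the rule if, starting from $Z$ at time $t$, all the stages are completed before time $s+1$.

Let $E:=(n+\sum_i|v_i|^2)^{1/2}$. For fixed velocities and fixed $x_Q$, with $Q\ne\emptyset$, we have
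\begin{equation}\label{tubes}
\mu^{n-|Q|}\int\mathbf 1_{(t,Z)\text{ obeys the rule}}\,dx_{Q^c}\le n^{2n}(CE)^n.
\end{equation}
Indeed, regard $Q$ as one cluster, and list in chronological order the $n-|Q|$ contacts which merge two clusters. There are at most $n^{2n}$ lists. Use as variables the initial relative positions of the listed pairs. Given the previous ones, the motions of two merging clusters are known up to a translation until they meet. The next variable is thus confined to a tube of volume at most $CE\eps^2$, which gives \eqref{tubes}.

\subsection{Contact sums}
A \emph{contact kernel} $a(t,Z)$ is a function on the $n$-particle configurations with one pair in contact. We define $\|a\|_1$ as above, with $dZ$ replaced by $dt$ times the flux of Lebesgue measure. Let $C^P(a)$ be $\mu^{-1/2}$ times the sum of $a$ over the same tuples as in $S^P$ and over their contact times, and let
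$$J(a):=\sum_P(-1)^{n-|P|}C^P(a)\,.$$
We say that $a$ is $C_*$-\emph{admissible} if $|a|\le e^{C_*n^4}$ and if there are at most $e^{C_*n^4}$ rules such that each point of its support obeys one of them.

\begin{Lem}\label{trace}
Let $a$ be $C_*$-admissible, and supported in $t\ge s$ at distance at least $2r$ from $\cB$. There is a constant $C$, independent of $n$ and $a$, such that
$$\|a\|_1\le m_0\le e^{-Cn}\quad\Longrightarrow\quad\tn{J(a)}\le e^{Cn^4}m_0^{1/4}.$$
\end{Lem}

\begin{proof}
Fix $P$. The \emph{isolated motion} of $n$ particles is the one in which those of $P$ move as hard spheres and the others move freely. It preserves $E$, $\varpi$ and Lebesgue measure. For $\delta\ll1/n$ put $\theta:=\delta/E$. During a time $\theta$ no particle moves by more than $\delta$. There are then at most $e^{C_0n^3}$ contacts, because $n$ equal balls in $\R^3$ have at most $(32n^{3/2})^{n^2}$ collisions \cite{BFK}. Define
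$$\tilde a(t,Z):=\sum\Big(1-\frac{t'-t}\theta\Big)a(t',Z')\,,\qquad a^\circ(t,Z):=\frac1\theta\sum a(t',Z')\,,$$
where the sums run over the contacts $(t',Z')$ of the isolated motion issued from $(t,Z)$ such that $t<t'\le t+\theta$.

Follow $\tilde a$ along the actual trajectory of a tuple. It has derivative $a^\circ$, and it jumps by $-a$ at the contacts. It also jumps when a molecule of the tuple collides with another molecule, and these jumps define a contact kernel $a'$ with $n+1$ particles. Outside a negligible event, $\tilde a$ vanishes whenever the tuple touches the body. Therefore
\begin{equation}\label{thick}
C^P(a)=\int S^P_t(a^\circ)\,dt+C^{P\cup\{n+1\}}(a')\,.
\end{equation}

The kernel $a'$ is $C_*$-admissible if $C_*$ exceeds an absolute constant, as we may assume. Its rules are obtained by deleting the new particle and then running the isolated motion. By Liouville's theorem and \eqref{tubes},
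$$\int\|a^\circ(t)\|_1\,dt\le\|a\|_1\,,\qquad[a^\circ]\le e^{Cn^4}\delta^{-1},\qquad\|a'\|_1\le Cn\delta\|a\|_1\,.$$
The last bound holds because the tuple is hit at a rate at most $CnE$, during a time $\delta/E$.

We iterate \eqref{thick}, using at step $j$ the parameters $m_j:=m_0^{(5/4)^j}$ and $\delta_j:=m_j^{1/2}$. The $j$-th kernel has norm at most $m_j$, and $\sum\delta_j\le r/2$. By Lemma \ref{static}(i), the $j$-th static term contributes at most $e^{C(n+j)^4}m_j^{1/4}$. These bounds add up to at most $e^{C'n^4}m_0^{1/4}$.

We stop at $j=\lfloor|\log\eps|\rfloor$. By invariance, the remainder has $L^1$ norm $O(\sqrt\mu\,m_j)$. It is therefore smaller than $\eps$ outside a negligible event.
\end{proof}

\section{Fluctuations away from the body}\label{sec-trees}

We now prove Theorem \ref{interior}. Let $h$ be one of the test functions and $I$ its interval. Choose $r$ so that $h$ is supported at distance $4r$ from $\cB$. The constants $C$ below do not depend on $\alpha$ or $\vartheta$. They depend on $h$ only through $r$ and the norms $\|\la v\ra^qh\|_{L^2(Mdxdv)}$. By density at fixed $\alpha$, we may thus assume that $h$ is smooth and compactly supported, and that the test functions in $F$ are bounded.

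Conditioning on $X(s)$ does not change the law of the observables. Evaluating $h$ in the fixed frame changes $\cM_I(h)$ by a quantity whose seminorm vanishes with $\vartheta$. We work in the fixed frame and let $\vartheta\to0$ at the end.

\subsection{Weighted collision trees}
A \emph{tree} with $n\ge2$ particles is a pseudo-trajectory in the sense of Lanford \cite{La}. Its root is a contact of particles $1$ and $2$ at a time $t_1\in I$. The particles move freely backward in time. At times $t_1>t_2>\dots>t_{n-1}>s$, particle $j+1$ is adjoined to a particle $i_j\le j$, at position $x_{i_j}+\eps\omega_j$ and with velocity $v_{j+1}$. If the pair is incoming, the adjunction has sign $-$ and the velocities are kept. If it is outgoing, the sign is $+$ and they are replaced by the precollisional ones. The \emph{type} of the tree is the list of the $i_j$ and of the signs.

The \emph{value} of a tree at time $t\in[s,t_{n-1}]$ is
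$$a_0\cdot\prod(\text{signs})\cdot\exp\Big(-\frac1\alpha\int_t^{t_1}\sum_ib(v_i)\,dt'\Big)\,w(t)\,,\qquad a_0:=h(x_1,v_1')-h(x_1,v_1)\,,$$
where $a_0$ is evaluated at the root. The weight $w$ cuts off the trees which are too extended or too large:
$$w(t):=\chi\Big(\int_t^{t_1}\max_i|v_i|\,dt'\Big)\exp\Big(-\int_t^{t_1}\gamma\,dt'\Big),\qquad\gamma:=\mathbf 1_{n\ge n_0}\,2^{(3/2)^{n-n_0}}E^2.$$
Here $n$ and $E$ take their current values and $n_0$ is large. The smooth function $0\le\chi\le1$ equals $1$ on $[0,r/2]$ and $0$ beyond $r$.

A tree is $\delta$-\emph{regular} if, for $\eps=0$, the following holds at the root and at each adjunction. All speeds are at most $1/\delta$, and the normal relative speed of the new pair is at least $\delta$. Moreover, if the backward free motion is prolonged from $t_j$ down to $s$, the new pair stays at distance at least $\delta(t_j-t)$ and all the other pairs stay at distance at least $\delta$.

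Almost every tree is regular for some $\delta$. Indeed, at each adjunction $v_{j+1}$ and the two scattered velocities have absolutely continuous laws, and the velocities which lead from a given point to a given moving point form a null set.

For a given type, a regular tree is determined by its configuration $Z$ at time $t$: run the free flow forward, and undo an adjunction at each contact. Let $g(t,Z)$ be its value for $t<t_{n-1}$, and let $g(t,Z):=0$ if there is no such tree. The value at $t=t_{n-1}$ defines a contact kernel $a$. Let $g^\flat$ be obtained from $g$ by replacing $w$ with $\dot w$. By \eqref{tubes}, $[g]$ and $[g^\flat]$ are bounded as $\eps\to0$.

\subsection{The branching process}
Give the root the measure
$$\alpha^{-1}a_0^2\,\big((v_1-v_2)\cdot\omega\big)_+M(v_1)M(v_2)\,dt_1dx_1dv_1dv_2d\omega\,.$$
Let each particle, backward in time, undergo adjunctions of each sign at rate $b(v_i)/\alpha$, with the usual collision law. We denote by $\av\cdot$ the integral over the root and this Markov process.

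The square of the exponential factor in the value of a tree is exactly the probability that no other adjunction takes place. Lanford's change of variables therefore gives
\begin{equation}\label{mass}
\sum_{\rm types}\mu^{n-1}\int g(t)^2M^{\otimes n}\le\av{w(t)^2}\,,\qquad\sum_{\rm types}\mu^{n-1}\int g^\flat(t)^2M^{\otimes n}\le\av{\dot w(t)^2}\,.
\end{equation}
The same holds after restriction to any set of trees.

\begin{Lem}\label{weight}
If $n_0$ is large enough, then $\av{\int_s^{t_1}\dot w^2dt}\le C\alpha^{12}$.
\end{Lem}

\begin{proof}
Let $y_q$ be the expectation of $\sum_i\la v_i\ra^q$, with time counted in units of $\alpha$. For $q\ge2$, conservation of energy gives
$$\la v'\ra^q+\la v_*'\ra^q\le\la v\ra^q+C_q\la v\ra^{q-2}\la v_*\ra^q.$$
Hence $y_q'\le C_qy_{q-1}$ and $y_2'\le Cy_2$. The process does not explode, and $y_q(t)\le C_qy_q(0)e^{Ct}$ with a rate $C$ independent of $q$. Summing over all the velocities created, the largest speed in the tree satisfies $\av{v_{\max}^q}\le C_q\alpha^{-C}$. The derivative of $\chi$ only contributes when $v_{\max}\ge\alpha^{-1/2}$. Taking $q$ large, its contribution is $O(\alpha^{12})$.

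We turn to the second factor of $w$. The total branching rate is at most $C_\alpha E^2$. Given the sequence of adjunction parameters, the time spent with $n_0+i$ particles therefore multiplies the expectation of $e^{-2\int\gamma}$ by at most $C_\alpha2^{-(3/2)^i}$. Each adjunction increases $E^2$ by a bounded amount on average. It follows that
$$\av{\textstyle\int\gamma^2e^{-2\int\gamma}dt}\le\sum_{j\ge0}C_\alpha^{j+1}2^{-(3/2)^j}\av{(E(s)^2+j)\mathbf 1_{n(s)\ge n_0}}\,.$$
This tends to zero as $n_0\to\infty$.
\end{proof}

\begin{Lem}\label{ortho}
Consider finitely many types, with bounded kernels $f$ supported on the corresponding regular trees. Then
$$\tn{\textstyle\sum_{\rm types}I_t(f)}^2\le2\limsup_{\eps\to0}\sum_{\rm types}\mu^{n-1}\int f^2M^{\otimes n}.$$
\end{Lem}

\begin{proof}
By Lemma \ref{static}(ii), it is enough to show that, outside a set of measure $o(\mu^{1-n})$, an unlabelled configuration comes from at most two labelled trees.

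Forward in time, four half-lines can leave a vertex of a tree, since either particle may survive, scattered or not. Call \emph{unused} those which the tree does not follow. For $\eps=0$ and almost every tree, an unused line meets no line of the tree and no unused line, apart from those leaving the same vertex. To see this, we may assume that the other line is determined before this vertex in the backward construction, exchanging the two lines if necessary. The velocity of the unused line then has an absolutely continuous conditional law.

Now let two trees have the same configuration, and run both forward. If they make the same choice at every contact before the root, they coincide up to the exchange of the labels $1$ and $2$. Otherwise the second tree follows an unused line of the first, and this line must end in a contact. The first contact involving an unused line is excluded, for small $\eps$, by the previous paragraph. We conclude by dominated convergence.
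\end{proof}

\subsection{The expansion}

\begin{Prop}\label{expansion}
One can choose $n_0$, $n_1$ and $\delta$, independent of $\eps$, such that
$$\tn{\cM_I(h)-H}\le C\alpha^6,\qquad H:=\sum_{\text{\rm types with }n\le n_1}I_s(g)\,.$$
\end{Prop}

\begin{proof}
{\bf Step 1. Evolution of one term.}
Fix a type and follow $g$ along the trajectory of a tuple. In free motion its derivative is $g^\flat+\alpha^{-1}\sum_ib(v_i)g$. It jumps by $-a$ at the contact of the last pair. By regularity there is no other contact inside the tuple on the support of $g$. Thanks to $\chi$, there is no collision with the body either.

When particle $i$ is hit by a molecule outside the tuple, $g$ jumps by
$$a^i(t,Z,z_{n+1}):=g(t,\dots,x_i,v_i',\dots)-g(t,Z)\,.$$
These jumps are the terms of $J(a^i)$ in which $i$ and $n+1$ are both molecules. The terms in which both are ghosts vanish, because $M\otimes M$ is invariant under scattering. The terms with exactly one ghost among them add up to $-\alpha^{-1}\int I_t\big((\mathcal K_i-b(v_i))g\big)dt$. Here, writing only the $i$-th argument,
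$$\mathcal K_ig:=\int\big(g(x_i,v_i')+g(x_i+\eps\omega,v_*')-g(x_i+\eps\omega,v_*)\big)\big((v_i-v_*)\cdot\omega\big)_+M(v_*)\,dv_*d\omega\,.$$
We used that $(\mathcal K_i-b(v_i))g$ has zero mean in $z_i$, by the same invariance. The terms in $b(v_i)$ cancel, and we obtain
\begin{equation}\label{duhamel}
J(a)=I_s(g)+\int I_t(g^\flat)\,dt+\frac1\alpha\sum_i\int I_t(\mathcal K_ig)\,dt+\sum_iJ(a^i)\,.
\end{equation}
The same computation for the one-particle function $h$ gives $\tn{\cM_I(h)-J(a_0\mathbf 1_I)}=0$.

\smallskip\noindent{\bf Step 2. The terms $\mathcal K_ig$.}
We claim that $\tn{I_t(\mathcal K_ig)}=0$. Since $[\mathcal K_ig]$ is bounded, it suffices by Lemma \ref{static}(ii) to show that $\mu^{n-1}\int(\mathcal K_ig)^2M^{\otimes n}\to0$. By the Cauchy--Schwarz inequality, the trees with $t_{n-1}-t\le\delta'$ contribute $O(\delta')$.

For the other trees, the next contact of particle $i$ occurs after a time bounded from below, with a partner whose path is determined by the remaining particles. If these are fixed, and $x_i$ is fixed up to $\eps$, the velocity of $i$ is confined to a set of measure $O(\eps^2)$. The collision measure of the event that $v_i'$, $v_*'$ or $v_*$ lies in this set tends to zero, locally uniformly in $v_i$. The Cauchy--Schwarz inequality then gives the claim.

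\smallskip\noindent{\bf Step 3. Iteration.}
The kernel $\sum_ia^i$ is the sum of the kernels $a$ of the types with one more particle, and of a remainder coming from irregular adjunctions. We iterate \eqref{duhamel} up to $n_1$ particles. By \eqref{mass} and Lemmas \ref{weight} and \ref{ortho}, the terms $g^\flat$ contribute at most $C\alpha^6$ altogether.

All the remaining contact kernels are admissible, with $C_*$ independent of $n_1$ and $\delta$. Integrating the weight over the adjunction times, the one with $n_1+1$ particles has norm at most
$$e^{C'n_1^2}\prod_{0\le j<n_1-n_0}2^{-(3/2)^j},$$
where $C'$ does not depend on $n_1$ or $\delta$. By Lemma \ref{trace}, its contribution is smaller than $\alpha^6$ for large $n_1$. Once $n_1$ is fixed, the norms of the irregular remainders, including that of the root, tend to zero with $\delta$. Lemma \ref{trace} applies to them as well.
\end{proof}

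\subsection{Averaging over the kick}

\begin{Prop}\label{erase}
With $\sigma$ as in Proposition {\rm\ref{kick}}, one has $\tn{\E_\xi H(Z+\sigma\xi)}\le C\alpha^6$.
\end{Prop}

\begin{proof}
Let $\mathcal Tg:=\E_\xi\,g(s,\cdot+\sigma\xi)$. For the ghost variables, the kick changes $M$ by a factor $1+O(\sigma)$ on the support. By Lemma \ref{static}(i), we may thus replace $\E_\xi I_s(g)(Z+\sigma\xi)$ by $I_s(\mathcal Tg)$. The operator $\mathcal T$ commutes with permutations and has norm $1+o(1)$ on our kernels. By Lemma \ref{static}(ii), it does not increase the seminorm.

Particle $1$ undergoes adjunctions of sign $+$ at a rate at least $b_0/\alpha$, during a time at least $K\alpha$. If $K_0$ is large, the trees in which it undergoes fewer than $k$ of them have mass at most $C\alpha^{12}$. By \eqref{mass} and Lemma \ref{ortho}, they contribute at most $C\alpha^6$.

In the other trees, consider the first $k$ scatterings of particle $1$, forward in time. After removing a further mass $\alpha^{12}$, we may assume that their times are uniformly separated from each other and from $s$. We may also assume that the relative velocity entering each of them is uniformly non-orthogonal to the relative velocity leaving the previous one. We split the remaining parameters into finitely many small cells, independent of $\eps$. In each cell we fix a direction $e$ transverse to the first relative velocity. In the rest of this proof, constants may depend on these choices.

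Take two trees of one cell whose configurations at time $s$ differ only by a change $\Delta v$ of $v_1$, parallel to $e$. The incoming lines of the partners of particle $1$ are the same in both trees. Let $\Delta z_j$ be the difference between the lines of particle $1$ before its $j$-th scattering, and let $\Delta p_j$ be the difference between the impact parameters. Then $|\Delta p_1|\ge c|\Delta v|\ge c'|\Delta z_1|$.

Suppose that $|\Delta z_j|\le C|\Delta p_j|$. The outgoing velocities differ by $\eps^{-1}\Lambda_j\Delta p_j$, up to a small relative error. Here $\Lambda_j$ is an isomorphism onto the plane orthogonal to the outgoing relative velocity. To leading order, $\Delta p_{j+1}$ is this difference multiplied by the flight time and projected along the next relative velocity. By non-orthogonality,
$$|\Delta p_{j+1}|\ge c\,\eps^{-1}|\Delta p_j|\,,\qquad|\Delta z_{j+1}|\le C|\Delta p_{j+1}|\,.$$
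Since $|\Delta p_k|\le2\eps$, we conclude that $|\Delta v|\le C\eps^k$.

For the restriction of $g$ to a cell, we thus have $\sup|\mathcal Tg|\le C\eps^k/\sigma=C\eps$. As $\|\mathcal Tg\|_1$ and $[\mathcal Tg]$ are bounded, Lemma \ref{static}(ii) gives $\tn{I_s(\mathcal Tg)}=0$.
\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{interior}}]
Proposition \ref{expansion} also holds without the body, with the same function $H$. The laws of the two gases on the support of the kernels are exponentially close. Hence (i) follows from Theorem \ref{free}.

For (ii), centre $F$, and regard $F$ and $\cM:=\cM_I(h)$ as functions of the state $Z$ at time $s$. Both are bounded in $L^4$. Propositions \ref{kick} and \ref{expansion} give, up to $o(1)$,
$$\E\big[F(Z)\cM(Z)\big]=\E\big[F(Z)\cM(Z+\sigma\xi)\big]=\E\big[F(Z)\,\E_\xi H(Z+\sigma\xi)\big]+O(\alpha^6\|F\|_{L^2})\,.$$
Proposition \ref{erase} concludes the proof.
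\end{proof}

\section{The motion of the body on the viscous time scale}\label{sec-hydro}

We return to the frame of the body. From now on, $o(1)$ refers to the hydrodynamic limit, and to the $L^2$ norm in the case of random variables.

\subsection{The random stress}
For $h\in\mathcal S$, set $N_\tau(h):=\alpha\cM_{[0,\tau/\alpha]}(h)$.

\begin{Lem}\label{BM}
{\rm(i)} The finite marginals of $(\zeta_0,W(0),N)$ converge in law, together with their covariances. The limit is Gaussian, and the $N(h)$ become Brownian motions with covariance $2\tau\int h\,\cL h'Mdxdv$, independent of $(\zeta_0,W(0))$.

{\rm(ii)} If $F$ is an observable which is bounded in $L^2$ and only involves times $t\le\tau/\alpha$, then $\Cov(F,N_{\tau'}(h)-N_\tau(h))=o(1)$ for $\tau'>\tau$.

{\rm(iii)} If $\cL h=0$, then $\cM_{[0,\tau/\alpha]}(h)=o(1)$.
\end{Lem}

\begin{proof}
Split time into $O(\alpha^{-2})$ windows of length $K\alpha$. We apply Theorem \ref{interior}(i) to equal or adjacent windows, and Theorem \ref{interior}(ii) to the other pairs. The covariances of $\cM$ over unions of windows are then given by \eqref{cov}, up to $O(\alpha^2\sqrt K)$. This proves (iii) and identifies the covariance of $N$. In (ii), the first window contributes $O(\alpha\sqrt K)$ and all the others $O(\alpha^5)$.

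For Gaussianity, use windows of length $\beta K\alpha$ separated by gaps of length $K\alpha$. The gaps contribute a variance $O(1/\beta)$. Let $\eps\to0$ along a subsequence, so that the initial variables and the increments $d_i$ of $N$ over the windows converge in law. By Theorem \ref{interior}(ii), the conditional expectation of $d_i$ given the previous variables is $O(\alpha^7)$ in $L^2$. After subtracting it, the $d_i$ are martingale differences.

Apply Theorem \ref{interior}(i) to blocks of $\beta$ consecutive windows. This gives the Lindeberg condition. It also shows that $\sum d_i^2$ is at $L^1$ distance $O(\beta^{-1/2})+o(1)$ from its mean. Letting $\beta\to\infty$ slowly as $\alpha\to0$, the martingale central limit theorem \cite{ML} applies. It applies as well to linear combinations, and under any bounded density depending on the initial variables. This proves (i).
\end{proof}

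Let $\mathcal H$ be the Hilbert space of pairs $\Phi=(\varphi,w)\in L^2(\Omega;\R^3)\times\R^3$, with $\|\Phi\|^2:=\int_\Omega|\varphi|^2+m|w|^2$. The momentum field
$$U_\tau(\Phi):=\zeta_{\tau/\alpha}(\varphi\cdot v)+m\,w\cdot W(\tau)$$
is asymptotically a white noise on $\mathcal H$. For a symmetric traceless tensor $\psi\in C_c^\infty(\Omega)$, define the random stress
$$\Sigma_\tau(\psi):=\int_0^{\tau/\alpha}\zeta_t(A:\psi)\,dt-2\nu\int_0^\tau U_{\tau'}(\dv\psi,0)\,d\tau'.$$
We have $v\cdot\nabla_x(\tilde A:\psi)=2\nu\,v\cdot\dv\psi+\cL h_2$ for some $h_2$. Both $\tilde A:\psi$ and $h_2$ belong to $\mathcal S$, by the classical estimates on $\cL$ \cite{CIP}. By the definition of $\cM$,
$$\alpha\int_0^{\tau/\alpha}\zeta_t(\cL h_2)\,dt=\alpha N_\tau(h_2)+O(\alpha)=o(1)\,,$$
and therefore
\begin{equation}\label{stress}
\Sigma_\tau(\psi)=N_\tau(\tilde A:\psi)+o(1)\,.
\end{equation}

\subsection{Stick and slip bounds}
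Let $\nabla^s$ denote the symmetric gradient. We introduce two spaces of pairs $(\varphi,w)$ with $\dv\varphi=0$:
\begin{itemize}
\item in $\mathcal V_0$, the field $\varphi$ is smooth and equal to $w$ near $\partial\Omega$;
\item in $\mathcal V_1$, it belongs to $H^1(\Omega)$ and $\varphi-w$ is tangent to $\partial\Omega$.
\end{itemize}
The stick and slip mobilities are
$$\cD_i(\lambda):=\sup_{\Phi\in\mathcal V_i}\big(2w\cdot e-B(\Phi,\Phi)\big)\,,\qquad B(\Phi,\Phi):=\lambda\|\Phi\|^2+2\nu\int_\Omega|\nabla^s\varphi|^2.$$
We also set $G_\tau:=\int_0^\infty e^{-\lambda\tau'}W(\tau+\tau')\cdot e\,d\tau'$. By stationarity, $\E G_0^2=\cD(\lambda)/\lambda$.

\begin{Prop}\label{sandwich}
For any body, the limit points of $\cD(\lambda)$ in the hydrodynamic limit lie in $[\cD_0(\lambda),\cD_1(\lambda)]$. Moreover, in any limit in law, the squared $L^2$ distance from $G_0$ to the Gaussian space of Lemma {\rm\ref{BM}} is at most $(\cD_1(\lambda)-\cD_0(\lambda))/\lambda$.
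\end{Prop}

\begin{proof}
We take a diagonal sequence along which the previous estimates hold for a countable dense family of test functions. After extraction,
$$\E[G_0U_0(\Phi)]\to\la\mathbf u,\Phi\ra\qquad\text{for some }\mathbf u=(u,\bar w)\in\mathcal H\,.$$
The limit of $\cD(\lambda)$ is then $\bar w\cdot e$. By time reversal, $\la\mathbf u,\Phi\ra$ is also the limit of
$$\int_0^\infty e^{-\lambda\tau}\,\E\big[(W(0)\cdot e)\,U_\tau(\Phi)\big]\,d\tau\,.$$

\smallskip\noindent{\bf Step 1. Conservation of mass.}
For $f\in C^\infty(\T)$, the sum $\sum_if(x_i-X)$ has derivative $\sum_i\nabla f(x_i-X)\cdot(v_i-V)$. By the law of large numbers, $\int_0^\tau U_{\tau'}(\Phi)d\tau'=o(1)$ for $\Phi=(\nabla f,-m^{-1}\int_\Omega\nabla f)$. Hence $\int_\Omega(u-\bar w)\cdot\nabla f=0$. This means that $\dv u=0$ and that $u-\bar w$ is tangent to $\partial\Omega$.

\smallskip\noindent{\bf Step 2. Conservation of momentum.}
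Let $\Phi\in\mathcal V_0$. The total momentum is constant, and Lemma \ref{BM}(iii) applies to $(\varphi-w)\cdot v$. Thus
$$U_\tau(\Phi)=U_0(\Phi)+2\nu\int_0^\tau U_{\tau'}(\dv\nabla^s\varphi,0)\,d\tau'+\Sigma_\tau(\nabla^s\varphi)+o(1)\,.$$
We multiply by $W(0)\cdot e$, and take the expectation and the Laplace transform. By \eqref{stress} and Lemma \ref{BM}(ii),
\begin{equation}\label{weak}
\lambda\la\mathbf u,\Phi\ra-2\nu\int_\Omega u\cdot\dv\nabla^s\varphi=w\cdot e\,.
\end{equation}

\smallskip\noindent{\bf Step 3. The energy inequality.}
We use a forward--backward decomposition, as in \cite{LZ}. Fix $\psi$ and $\Delta>0$, and let $d_j:=\Sigma_{(j+1)\Delta}(\psi)-\Sigma_{j\Delta}(\psi)$. By \eqref{stress} and Lemma \ref{BM}, these variables are asymptotically orthogonal to each other and to $U_0$, with variance $4\nu\Delta\|\psi\|_{L^2}^2$. Each $d_j$ is also asymptotically orthogonal to $W(\tau)$ for $\tau\le j\Delta$.

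Under time reversal the stress is even and $U$ is odd. Hence
$$d_j+4\nu\int_{j\Delta}^{(j+1)\Delta}U_\tau(\dv\psi,0)\,d\tau$$
is asymptotically orthogonal to $G_{(j+1)\Delta}$. We split the integral defining $G_0$ at $j\Delta$ and $(j+1)\Delta$. Since $\tau\mapsto G_\tau$ is Lipschitz in $L^2$, we find
$$\E[G_0d_j]=-4\nu\Delta\,e^{-\lambda j\Delta}\int_\Omega u\cdot\dv\psi+O(\Delta^{3/2})+o(1)\,.$$

Project $G_0$ on the span of $U_0(\Phi)$ and of the $d_j$ with $j\Delta\le T$. In the hydrodynamic limit followed by $\Delta\to0$ and $T\to\infty$, the square norm of this projection tends to
\begin{equation}\label{proj}
\frac{\la\mathbf u,\Phi\ra^2}{\|\Phi\|^2}+\frac{2\nu}\lambda\,\frac{(\int_\Omega u\cdot\dv\psi)^2}{\|\psi\|^2_{L^2}}\,\cdot
\end{equation}
By Bessel's inequality, this is at most $\bar w\cdot e/\lambda$. We take the supremum over $\Phi$ and $\psi$, recalling that $\dv u=0$. It follows that $\nabla^su\in L^2(\Omega)$, so that $\mathbf u\in\mathcal V_1$ by Korn's inequality, and that
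\begin{equation}\label{energy}
B(\mathbf u,\mathbf u)\le\bar w\cdot e\,.
\end{equation}

\smallskip\noindent{\bf Step 4. Conclusion.}
Equation \eqref{weak} now reads $B(\mathbf u,\Phi)=w\cdot e$ for $\Phi\in\mathcal V_0$. As $B(\mathbf u-\Phi,\mathbf u-\Phi)\ge0$, this gives $B(\mathbf u,\mathbf u)\ge\cD_0$. Together with \eqref{energy}, we obtain
$$\cD_0\le B(\mathbf u,\mathbf u)\le\bar w\cdot e\le2\bar w\cdot e-B(\mathbf u,\mathbf u)\le\cD_1\,.$$
Finally, the supremum of \eqref{proj} is at least $\cD_0/\lambda$, whereas $\lim\E G_0^2\le\cD_1/\lambda$. This proves the second statement.
\end{proof}

\subsection{The smooth and rough balls}
We recall two classical solutions of the Stokes problem outside a ball in $\R^3$ (see \cite[\S\S20, 24]{LL}). The stick mobility is $\cD_*(\lambda)$, and it is approached by compactly supported fields which are constant near the ball. With perfect slip, the least possible dissipation $2\nu\int|\nabla^s\varphi|^2$ is $4\pi\nu R|w|^2$.

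\begin{proof}[Proof of Theorem {\rm\ref{smooth}}]
Compactly supported test fields give $\liminf_{L\to\infty}\cD_0\ge\cD_*$. The maximizers defining $\cD_1$ have bounded energy $B$. As $L\to\infty$, they converge weakly along a subsequence to a slip field outside the ball. By lower semicontinuity,
$$\limsup_{L\to\infty}\cD_1\le\sup_w\big(2w\cdot e-4\pi\nu R|w|^2\big)=\frac1{4\pi\nu R}\,\cdot$$
We conclude with Proposition \ref{sandwich}.
\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{rough}}]
{\bf Step 1. Roughness forces no slip.}
This is the rugosity effect of \cite{CFS}. As before, $\liminf\cD_0\ge\cD_*$ when $L,\ell\to\infty$. Let $(\varphi,w)$ be the maximizer for $\cD_1$. Each bead is centred in a cubic cell of side $1/\ell$ which does not meet the ball. We extend $\varphi$ inside the beads, cell by cell, with uniform control of $\varphi$ and $\nabla^s\varphi$ in $L^2$ (see \cite{OSY}). By Korn's inequality, the extensions are bounded in $H^1(\{R<|x|<R+1\})$.

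Let $Q$ be a cube made of eight cells, each containing a bead. The only rigid velocity field tangent to the eight spheres is zero. By compactness and scaling,
$$\int_Q|\varphi-w|^2\le C\ell^{-2}\int_Q|\nabla^s\varphi|^2.$$
Such cubes cover the shell $5<\ell(|x|-R)<6$. The mean of $|\varphi-w|^2$ on this shell is thus $O(1/\ell)$, and every weak limit satisfies $\varphi=w$ on the sphere $|x|=R$. By lower semicontinuity, $\limsup\cD_1\le\cD_*$. Hence both mobilities converge to $\cD_*(\lambda)$, for all $\lambda$ and $e$.

\smallskip\noindent{\bf Step 2. Identification of the process.}
Since $W(\tau)$ is Gaussian with covariance $m^{-1}{\rm Id}$, we have $\E|Y(\tau)-Y(\tau')|^4\le C|\tau-\tau'|^4$. This gives tightness and the convergence of covariances along subsequences.

Consider a limit point. By Proposition \ref{sandwich} and Step 1, the variables
$$G_0=\lambda\int_0^\infty e^{-\lambda\tau}\,Y(\tau)\cdot e\,d\tau\,,\qquad\lambda>0\,,\ |e|=1\,,$$
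are jointly Gaussian, with variances $\cD_*(\lambda)/\lambda$. They span the same closed space as the $Y(\tau)$, so that $Y$ is a centred Gaussian process. Its increments are stationary, and its covariance matrices are symmetric by time reversal. These variances therefore determine its law, which is that of $Y_*$.
\end{proof}

\end{document}
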